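\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defini}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fh}{\mathfrak h}
\newcommand{\one}{\mathbf 1}
\newcommand{\br}{\mathbf r}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\wt}{\widetilde}
\numberwithin{equation}{section}
\begin{document}
\begin{center}
{\LARGE A note on the arithmetic of the $\Theta$-invariant\\[2mm] and its higher-loop analogues}
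\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip5mm
\begin{abstract}
We strengthen the theorem of Cattaneo and Shimizu on the $\Theta$-invariant in two ways, at every loop order and for every semi-simple Lie algebra. We extend the invariants from closed 3-manifolds to 3-manifolds with torus boundary, and we prove that they lie in any field of definition of the local system and commute with Galois conjugation. For a hyperbolic 3-manifold of finite volume they lie in the invariant trace field. This proves the arithmeticity conjecture of Dimofte, Gukov, Lenells and Zagier for all terms with at least two loops, where in the cusped case the Feynman integrals are those defined here.
\end{abstract}

\section{Introduction}
The Chern--Simons perturbation theory of S.~Axelrod and I.~M.~Singer \cite{AS} and M.~Kontsevich \cite{K1} assigns a series of configuration space integrals to a closed framed 3-manifold with an acyclic flat connection. R.~Bott and A.~S.~Cattaneo \cite{BC} gave a topological construction of the 2-loop term, the $\Theta$-invariant, which requires a certain cohomology group to vanish. Cattaneo and T.~Shimizu \cite[Theorem~2.3]{CS} removed this requirement by adding the dumbbell graph. H.~Kodani and B.~Liu \cite{KL} extended their theorem to all loop orders. Non-acyclic connections on closed manifolds are treated in \cite{CM,Ia,MW}.

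These theorems produce real or complex numbers, with no restriction on their values. For the trivial connection on a rational homology sphere the values are rational \cite{KT,Le}. T.~Dimofte, S.~Gukov, J.~Lenells and D.~Zagier \cite[Conjecture~1]{DGLZ} conjectured that, for the holonomy of a hyperbolic 3-manifold of finite volume, the terms $S_2,S_3,\ldots$ with at least two loops lie in one number field. For cusped manifolds there is a different series, defined from an ideal triangulation, whose coefficients are algebraic by construction \cite{DG,GSW}. It is not known to be given by Feynman integrals on the manifold. Closer to our setting are Shimizu's Morse theoretic description of the 2-loop term for $SU(2)$ \cite{Sh}, and the 1-loop invariants of manifolds with torus boundary in \cite{Po,KS,IM}.

In this note we define the integrals to all orders for compact 3-manifolds bounded by a possibly empty union of tori, and prove their invariance (Theorem~\ref{inv}). We then show that they lie in any field of definition of the local system, commute with all embeddings of that field in $\CC$, and have controlled denominators (Theorem~\ref{arith}). In particular the invariant of \cite{CS} is always an algebraic number, and the terms $S_2,S_3,\ldots$ of a hyperbolic manifold lie in its invariant trace field (Corollary~\ref{cor}).

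For closed manifolds this proves the conjecture for the integrals in their established form \cite{BC,CS,KL}. For cusped manifolds the integrals of \cite{DGLZ} are formal, and we prove the conjecture for the definition given below. We do not prove that our series equals that of \cite{DG}. The 1-loop term, which is a torsion, is not discussed.

Several ideas are borrowed. The use of an exterior algebra to sum over graphs is from \cite{AS}, and the involution at a bivalent vertex is from \cite{K1}. Mirror images at a boundary are used in \cite{K2,CMR}, and Borel reductions on a boundary in \cite{FG}. Choosing a different propagator on each edge, so that an integral becomes a count, is the method of \cite{KT,Le}.

Section~2 contains the definitions and the statements. In Section~3 we construct and compare propagators. Section~4 proves the invariance, Section~5 the arithmeticity, and Section~6 the corollary.

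\subsection*{Conventions}
Products carry the product orientation. To restrict a differential form to a submanifold means to pull it back. The letter $K$ denotes a field which can be embedded in $\CC$. Whenever we use smooth forms with values in a local system over $K$, we assume $K=\CC$.

\section{The invariants}
Let $M$ be a compact connected oriented 3-manifold whose boundary $\Sigma$ is a possibly empty union of tori. Let $\gamma\subset\Sigma$ consist of one essential simple closed curve on each torus, and let $\gamma'$ be a disjoint parallel copy of $\gamma$.

We fix a framing $TM\cong M\times\RR^3$. All framings are required to send the inward half-space at each point of $\Sigma$ to $\RR^3_+=\RR^2\times[0,\infty)$. Any trivialization of $TM$ is homotopic to such a framing: its Gauss map $\Sigma\to S^2$ pulls $TS^2$ back to $T\Sigma$, so it has degree zero on each torus.

\subsection{Regular local systems}
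Let $E$ be a local system of semi-simple Lie algebras over $K$ on $M$, for example the adjoint local system of a representation of $\pi_1(M)$ in a semi-simple group. Let $\fb\subset E|_\Sigma$ be a local system of Borel subalgebras. Put $\fn=[\fb,\fb]$ and $\fh=\fb/\fn$. We assume that $\fh$ has trivial holonomy, which is automatic if the holonomy of $E$ consists of inner automorphisms. Let $\cE\subset E$ be the sheaf of flat sections whose values on $\Sigma$ lie in $\fb$.

\begin{defini}
The pair $(E,\fb)$ is \emph{regular} if $H^0(M;E)=0$ and the restriction map $H^1(M;\cE)\to H^1(\gamma;\fh)$ is an isomorphism.
\end{defini}
The second condition says that the eigenvalues of the holonomy along $\gamma$ parametrize the infinitesimal deformations of $(E,\fb)$; compare \cite{Po}. If $M$ is closed, regular means acyclic, by Poincar\'e duality. In Sections 2--5 we assume that $(E,\fb)$ is regular.

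\subsection{Compactified configuration spaces}
For a finite set $V$, let $C_V(M)$ be the Fulton--MacPherson--Axelrod--Singer compactification of the configuration space $\Conf_V(\mathring M)$ (see \cite{AS}, and \cite{CMR,CILW} when $\Sigma\ne\emptyset$). It is a compact manifold with corners, and the maps forgetting points are smooth. There are two kinds of faces of codimension one, indexed by subsets $A\subset V$. The framing identifies their interiors as follows.
\begin{itemize}
\item On $\partial_A$, where $|A|\ge2$, the points of $A$ collide in $\mathring M$. The interior of this face is $\Conf_{V/A}(\mathring M)\times X_A$, with $X_A=\Conf_A(\RR^3)/(\RR^3\rtimes\RR_{>0})$.
\item On $\partial^\Sigma_A$, where $|A|\ge1$, the points of $A$ tend to one point of $\Sigma$. The interior is $\Conf_{V\setminus A}(\mathring M)\times\Sigma\times Y_A$, with $Y_A=\Conf_A(\mathring\RR^3_+)/(\RR^2\rtimes\RR_{>0})$.
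\end{itemize}
The groups act by translations and dilations, so $\dim X_A=3|A|-4$ and $\dim Y_A=3|A|-3$.

We write $C_n(M)$ when $V=\{1,\ldots,n\}$. Let $q:C_2(M)\to M^2$ be the blow-down map, and identify the diagonal $\Delta$ with $M$. Then $q$ is a diffeomorphism away from
$$B=q^{-1}(\Delta)=(M\times S^2)\cup_{\Sigma\times S^2}(\Sigma\times Y).$$
Here $Y$, the compactification of $Y_{\{1,2\}}$, is a 3-ball blown up at an interior point. It deformation retracts to its inner boundary $S^2$. Its outer boundary is the union of two discs $D_i=\{x_i\in\partial\RR^3_+\}$, $i=1,2$, which meet in a circle. The corner $\partial_1^\Sigma\cap\partial_2^\Sigma$ is $C_2(\Sigma)$, and it meets $B$ in $\partial C_2(\Sigma)=\Sigma\times(D_1\cap D_2)$.

Let $s:x\mapsto\bar x$ be the reflection in $\partial\RR^3_+$. We have smooth maps
$$p=\frac{x_2-x_1}{|x_2-x_1|}:B\to S^2,\qquad \bar p=\frac{\bar x_2-x_1}{|\bar x_2-x_1|}:Y\to S^2.$$
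The map $\bar p$ has values in the closed lower hemisphere and is constant on the inner boundary. If $T$ denotes the involution exchanging the two points, then
\begin{equation}\label{sym}
p\circ T=-p,\qquad \bar p\circ T=-s\circ\bar p,\qquad \bar p|_{D_1}=s\circ p,\qquad \bar p|_{D_2}=p.
\end{equation}
Let $\Omega^*_-(S^2)$ be the complex of forms which change sign under both $s$ and the antipodal map.

\subsection{The tensors $\Tr$, $\one$ and $\br$}
Let $\langle\,,\rangle$ be the Killing form. Define $\Tr:\Lambda^*E\to K$ by $\Tr(a\wedge b\wedge c)=\langle[a,b],c\rangle$ in degree three, and by zero in the other degrees. Let $\one$ be the flat section of $E\otimes E$ dual to the Killing form. On $\Sigma$ put
$$N=\fn\otimes\fb+\fb\otimes\fn\subset E\otimes E.$$
The Killing form makes $\fn$ dual to $E/\fb$. The canonical element of $\fn\otimes(E/\fb)$ gives a flat section $\one_+$ of $(E\otimes E)/N$. Let $\one_-$ be its transpose, and set $\br=\one_+-\one_-$.

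Over $\CC$ we may choose, locally on $\Sigma$, a flat Cartan subalgebra $\mathfrak t\subset\fb$ and flat root vectors with $\langle e_\alpha,e_{-\alpha}\rangle=1$. Then $\one_\pm$ are represented by $\sum_{\alpha>0}e_{\pm\alpha}\otimes e_{\mp\alpha}$, and $\one=\one_++\one_0+\one_-$ with $\one_0\in\mathfrak t\otimes\mathfrak t$. Hence every lift $\wt\br$ of $\br$ to $E\otimes E$ satisfies
\begin{equation}\label{rb}
\one+\wt\br\in\fb\otimes E,\qquad \one-\wt\br\in E\otimes\fb.
\end{equation}

\subsection{Propagators}
Let $\cF\subset q^*(E\boxtimes E)$ be the sheaf of flat sections with values in $\fb\boxtimes E$ on $\partial_1^\Sigma$ and in $E\boxtimes\fb$ on $\partial_2^\Sigma$. We write $\Omega^*(C_2(M);\cF)$ for the complex of smooth forms with values in $q^*(E\boxtimes E)$ whose restrictions to these two faces have values in these subsystems. The complexes $\Omega^*(M^2;\cE\boxtimes\cE)$, $\Omega^*(M;\cE\otimes\cE)$ and $\Omega^*(B;\cF)$ are defined in the same way. A form on a union of faces, such as $B$, is a family of forms which agree on the intersections. The involution $T$ acts on the coefficients by exchanging the factors.

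Since $\gamma\times\gamma'\subset C_2(\Sigma)$, restriction and the projection $\fb\to\fh$ give a map
$$\per:H^2(C_2(M);\cF)\to H^2(\gamma\times\gamma';\fh\boxtimes\fh).$$

\begin{defini}\label{adm}
A form $\omega\in\Omega^j(C_2(M);\cF)$, $j\ge1$, is \emph{admissible} if there are $\eta\in\Omega^j_-(S^2)$ and $\xi\in\Omega^j(M;\cE\otimes\cE)$ such that
\begin{itemize}
\item[(1)] $\omega|_{M\times S^2}=p^*\eta\,\one+q^*\xi$,
\item[(2)] $\omega|_{\Sigma\times Y}\equiv p^*\eta\,\one-\bar p^*\eta\,\br+q^*\xi$ modulo $N$,
\item[(3)] $T^*\omega=-\omega$.
\end{itemize}
A \emph{propagator} is a closed admissible 2-form with $\int_{S^2}\eta=1$ and $\per[\omega]=0$.
\end{defini}
The forms $\eta$ and $\xi$ are determined by $\omega$ and depend linearly on it. The values of $\xi$ are skew-symmetric tensors.

\begin{prop}\label{prop}
Propagators exist. Any two of them differ by $d\beta$ for an admissible 1-form $\beta$.
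\end{prop}
The proof is given in Section~3.

\subsection{The invariants}
Let $\pi_v:C_V(M)\to M$ be the position of the point $v$. We use forms with values in the exterior algebra of $\bigoplus_{v\in V}\pi_v^*E$, and write $a_v$ for a vector $a$ placed in the summand $v$. For $u\neq v$, let $\omega_{uv}$ be the pull-back of $\omega$ by the map which keeps the points $u,v$, followed by $a\otimes b\mapsto(a\otimes b)_{uv}=a_u\wedge b_v$. Condition (3) gives $\omega_{uv}=\omega_{vu}$. Let $\xi_v$ be $\pi_v^*\xi$ followed by $a\otimes b\mapsto a_v\wedge b_v$. Put
$$L_V(\omega)=\sum_{\{u,v\}\subset V,\ u\ne v}\omega_{uv}+\frac12\sum_{v\in V}\xi_v.$$
All the terms have form degree two and exterior degree two, so they commute. For $V=\{1,\ldots,2n\}$ and $y_v\in\Lambda^*\pi_v^*E$, set $\Tr_V(y_1\wedge\cdots\wedge y_{2n})=\prod_v\Tr(y_v)$.

\begin{defini}
For a propagator $\omega$ and $n\ge1$, let
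$$I_n(M,E)=\frac1{(2n)!\,(3n)!}\int_{C_{2n}(M)}\Tr_V\bigl(L_V(\omega)^{3n}\bigr).$$
Define $S_{n+1}(M,E)$ by $\sum_{n\ge1}S_{n+1}\hbar^n=\log\bigl(1+\sum_{n\ge1}I_n\hbar^n\bigr)$. The framing, $\fb$ and $\gamma$ are omitted from the notation.
\end{defini}

\begin{theorem}\label{inv}
$I_n(M,E)$ does not depend on the propagator, and depends on the framing only through its homotopy class.
\end{theorem}

For an embedding $\sigma:K\to\CC$ we write $E^\sigma=E\otimes_{K,\sigma}\CC$, and similarly $\fb^\sigma$. Regularity is unaffected by extension of scalars.

\begin{theorem}\label{arith}
Let $(E,\fb)$ be a regular pair over $K$. There are elements $z_1,z_2,\ldots\in K$ such that
$$I_n(M,E^\sigma)=\sigma(z_n)$$
for every $n$ and every embedding $\sigma:K\to\CC$. If $K$ is a number field, there is an integer $D\ge1$ such that $D^n(2n)!\,(3n)!\,z_n$ is an algebraic integer for every $n$.
\end{theorem}

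\begin{cor}\label{cor}
\begin{itemize}
\item[(1)] If $M$ is closed and $E$ is an acyclic local system of complex semi-simple Lie algebras, then all the $I_n(M,E)$ and $S_{n+1}(M,E)$ lie in one number field.
\item[(2)] Let $\mathring M$ be a complete hyperbolic manifold of finite volume, and let $E$ be the adjoint local system of its holonomy in $PSL_2(\CC)$. Let $\fb$ be given by the fixed points of the cusps. Then $(E,\fb)$ is regular for every $\gamma$, and for every framing all the $I_n(M,E)$ and $S_{n+1}(M,E)$ lie in the invariant trace field of $M$.
\end{itemize}
\end{cor}
These statements are proved in Sections 4, 5 and 6 respectively.

\begin{remark}
Expanding $L_V(\omega)^{3n}$ writes $I_n$ as the usual sum over trivalent graphs with $2n$ vertices, with $\xi$ on the self-loops, and $S_{n+1}$ is the sum over the connected ones. For closed $M$ our propagators are propagators in the sense of \cite{CS,KL}, so we recover the series of \cite{KL} up to sign conventions. Real local systems are included by complexification. For $n=1$ we get
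$$-12\,I_1=Z_\Theta-\tfrac32Z_{O-O},$$
where $Z_\Theta$ and $Z_{O-O}$ are the theta and dumbbell integrals. This is the invariant of \cite{CS}. (The version of March 2019 has $3$ in place of $3/2$. The factor $1/2$ appears in the proof of its Lemma~4.4, and $3/2$ is the ratio used in \cite{KL}.) The Chern--Simons action in \cite{DGLZ} is normalized with a rational multiple of the Killing form. Such a change only multiplies $S_{n+1}$ by a rational number.
\end{remark}

\section{Proof of Proposition~\ref{prop}}
We use two standard properties of the complexes of forms introduced above.
\begin{itemize}
\item[(A)] They compute the cohomology of the indicated sheaves, compatibly with pull-backs and with maps of coefficients.
\item[(B)] A form on a union of closed faces which satisfies the conditions on its values extends to such a form on the whole manifold.
\end{itemize}
We recall why, since the reasons are needed again in Section~5. Take a corner chart and flat bases of $E$ adapted to $\fb$. The conditions then say that certain components restrict to zero on certain faces. The radial homotopy preserves the faces and gives the Poincar\'e lemma. Cut-off functions show that the sheaves of forms are soft, whence (A). For (B), a local extension is an alternating sum of pull-backs by the coordinate projections to the faces and their intersections. A partition of unity patches the local extensions.

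\subsection{Two cohomological lemmas}
\begin{lemma}\label{inj}
The map $H^*(M^2;\cE\boxtimes\cE)\to H^*(\Sigma^2;\fh\boxtimes\fh)$ is injective, and $\per\circ q^*$ is an isomorphism on $H^2(M^2;\cE\boxtimes\cE)$.
\end{lemma}
\begin{proof}
We have $H^0(M;\cE)=0$, so the second assertion follows from regularity and the K\"unneth formula. For the first it suffices to show that $H^*(M;\cE)\to H^*(\Sigma;\fh)$ is injective. In degree one this follows from regularity.

Let $\cE'$ be the kernel of $\cE\to\fh$. Since $\dim\Sigma=2$, the groups $H^3(M;\cE)$ and $H^3(M;\cE')$ are quotients of $H^3(M,\Sigma;E)\cong H^0(M;E)^*=0$. Thus $H^2(M;\cE)\to H^2(\Sigma;\fh)$ is onto. The Euler characteristics of $M$ and $\Sigma$ vanish, and hence so does that of $\cE$. Therefore
$$\dim H^2(M;\cE)=\dim H^1(M;\cE)=\dim H^1(\gamma;\fh)=\dim H^2(\Sigma;\fh),$$
and the map is injective in degree two as well.
\end{proof}

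By (B) there is an exact sequence of complexes
\begin{equation}\label{mv}
0\to P^*\to\Omega^*(C_2(M);\cF)\oplus\Omega^*(M;\cE\otimes\cE)\to\Omega^*(B;\cF)\to0,
\end{equation}
where the last map is $(\alpha,\xi)\mapsto\alpha|_B-q^*\xi$ and $P^*$ is its kernel.

\begin{lemma}\label{exc}
The map $\theta\mapsto(q^*\theta,\theta|_\Delta)$ induces an isomorphism $H^*(M^2;\cE\boxtimes\cE)\cong H^*(P^*)$.
\end{lemma}
\begin{proof}
The map $q$ identifies $C_2(M)\setminus B$ with $M^2\setminus\Delta$, and it identifies $\cF$ with $\cE\boxtimes\cE$ there. So $q^*:H^*(M^2,\Delta;\cE\boxtimes\cE)\to H^*(C_2(M),B;\cF)$ is an isomorphism. By (A), the total complex of the commutative square of forms on $M^2$, $\Delta$, $C_2(M)$ and $B$ is acyclic. In view of (\ref{mv}), this is the assertion.
\end{proof}

\subsection{Existence}\label{exist}
Choose $\eta\in\Omega^2_-(S^2)$ with integral one, a primitive $\eta'$ of $\eta$ on the closed lower hemisphere, and a smooth lift $\wt\br$ of $\br$. Put
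$$\omega_B=p^*\eta\,\one\ \text{ on }M\times S^2,\qquad \omega_B=p^*\eta\,\one-d(\bar p^*\eta'\,\wt\br)\ \text{ on }\Sigma\times Y.$$
These closed forms agree on $\Sigma\times S^2$, where $\bar p$ is constant. Since $d\wt\br$ has values in $N$, the second is congruent to $p^*\eta\,\one-\bar p^*\eta\,\br$ modulo $N$. By (\ref{sym}) and (\ref{rb}), we have $\omega_B\in\Omega^2(B;\cF)$.

Let $o\in H^3(M^2;\cE\boxtimes\cE)$ be the image of $[\omega_B]$ under the connecting map of (\ref{mv}) and Lemma~\ref{exc}. The sequence (\ref{mv}) and Lemma~\ref{exc} have analogues for $q:C_2(\Sigma)\to\Sigma^2$ with coefficients $\fh\boxtimes\fh$, and restriction maps the one sequence to the other. The image of $\omega_B$ on $\partial C_2(\Sigma)$ is zero, because $p^*\eta$ and $\bar p^*\eta$ vanish on the circle $D_1\cap D_2$. Thus $o$ maps to zero in $H^3(\Sigma^2;\fh\boxtimes\fh)$, and $o=0$ by Lemma~\ref{inj}.

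Consequently there are closed forms $\hat\omega\in\Omega^2(C_2(M);\cF)$ and $\hat\xi\in\Omega^2(M;\cE\otimes\cE)$ with $\hat\omega|_B=\omega_B+q^*\hat\xi$. By Lemma~\ref{inj}, we can add $(q^*\theta,\theta|_\Delta)$ for a closed form $\theta$ so that $\per[\hat\omega]=0$. Then also $\per[T^*\hat\omega]=0$, since $\gamma$ and $\gamma'$ can be exchanged by an isotopy of $\Sigma$. By (\ref{sym}), both $p^*\eta\,\one$ and $\bar p^*\eta\,\br$ change sign under $T$. Hence $\frac12(\hat\omega-T^*\hat\omega)$ is a propagator.

\subsection{Comparison of two propagators}
Let $\omega_0,\omega_1$ be propagators, with forms $\eta_0,\xi_0$ and $\eta_1,\xi_1$. Write $\eta_1-\eta_0=d\lambda$ with $\lambda\in\Omega^1_-(S^2)$. By (\ref{sym}), (\ref{rb}) and (B), there is $\beta_1\in\Omega^1(C_2(M);\cF)$ which restricts to $p^*\lambda\,\one$ on $M\times S^2$ and to $p^*\lambda\,\one-\bar p^*\lambda\,\wt\br$ on $\Sigma\times Y$. Then
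$$(\omega_1-\omega_0-d\beta_1)|_B=q^*(\xi_1-\xi_0)+\nu,$$
where $\nu$ is closed, vanishes on $M\times S^2$, and has values in $N$ on $\Sigma\times Y$.

Since $H^2(\Sigma\times Y,\Sigma\times S^2;N)=0$, the form $\nu$ has a primitive which also vanishes on $M\times S^2$ and has values in $N$ on $\Sigma\times Y$. Extend this primitive to $\beta_2\in\Omega^1(C_2(M);\cF)$. Now $(\omega_1-\omega_0-d\beta_1-d\beta_2,\ \xi_1-\xi_0)$ is a cocycle of $P^*$ whose first component is killed by $\per$. By Lemmas~\ref{inj} and~\ref{exc} it equals $d(\beta_3,\zeta)$ for some $(\beta_3,\zeta)\in P^1$.

The form $\hat\beta=\beta_1+\beta_2+\beta_3$ satisfies (1) and (2) of Definition~\ref{adm} with the forms $\lambda,\zeta$, and $d\hat\beta=\omega_1-\omega_0$. So $\beta=\frac12(\hat\beta-T^*\hat\beta)$ is as required. \qed

\section{Proof of Theorem~\ref{inv}}
Let $\omega_0$ and $\omega_1=\omega_0+d\beta$ be propagators, with $\beta$ admissible. The form $\wt\omega=\omega_0+d(t\beta)$ on $[0,1]\times C_2(M)$ is closed and joins $\omega_0$ to $\omega_1$. It satisfies the conditions of Definition~\ref{adm} with closed forms $\wt\eta$ on $[0,1]\times S^2$ and $\wt\xi$ on $[0,1]\times M$. Note that $\wt\eta^2=0$ for dimensional reasons.

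Put $\wt L_V=L_V(\wt\omega)$, and apply Stokes' theorem to the closed form $\Tr_V(\wt L_V^{3n})$ on $[0,1]\times C_{2n}(M)$. Independence of the propagator then follows from the next two propositions.

\begin{prop}\label{inner}
The integral of $\Tr_V(\wt L_V^{3n})$ over each $[0,1]\times\partial_A$ is zero.
\end{prop}
\begin{prop}\label{wall}
The integral of $\Tr_V(\wt L_V^{3n})$ over each $[0,1]\times\partial^\Sigma_A$ is zero.
\end{prop}
The first is proved by the classical arguments of \cite{K1,AS}. For distinct variable points $x,y\in\RR^3$, we write $\wt\eta(x,y)$ for the pull-back of $\wt\eta$ by the direction of $y-x$. Thus
\begin{equation}\label{odd}
\wt\eta(y,x)=\wt\eta(\bar x,\bar y)=-\wt\eta(x,y).
\end{equation}

\subsection{Proof of Proposition~\ref{inner}}
Let $*\in V/A$ be the image of $A$. Let $\delta$ be the homomorphism of exterior algebras which sends $a_*$ to $\sum_{v\in A}a_v$ and fixes the other summands. By (1) and the skew-symmetry of $\wt\xi$, on the face we have
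$$\wt L_V=\delta\bigl(\wt L_{V/A}\bigr)+\sum_{u<v\text{ in }A}\wt\eta(x_u,x_v)\,\one_{uv}.$$
The first term is pulled back from $[0,1]\times\Conf_{V/A}(\mathring M)$. Since $\wt\eta^2=0$, the other terms enter $\wt L_V^{3n}$ through the products $\eta_G=\prod_{uv\in G}\wt\eta(x_u,x_v)$ over the edges of simple graphs $G$ with vertex set $A$.

Suppose $A=\{u,v\}$. Only the graph with one edge can have a non-zero integral along $X_A=S^2$. Its contribution contains the factor $\Tr_A(\one_{uv}\wedge\delta(y))$ with $y\in\Lambda^4E$. For $y=a\wedge b\wedge c\wedge d$ this factor is
$$\pm2\,\bigl\langle[[a,b],c]+[[b,c],a]+[[c,a],b],\,d\bigr\rangle=0.$$

Suppose $|A|\ge3$. We show that the integral of $\eta_G$ along $X_A$ is the zero form on $[0,1]$.

If all valences of $G$ are at least three, then $\deg\eta_G\ge3|A|>\dim([0,1]\times X_A)$, so $\eta_G=0$. If a vertex $v$ has valence at most one, then $\eta_G$ is pulled back from $[0,1]\times X_{A\setminus v}\times S^2$, and $\dim(X_{A\setminus v}\times S^2)<\dim X_A$. Finally, let $v$ have exactly two neighbours $u,w$. The involution $x_v\mapsto x_u+x_w-x_v$ is defined on $X_A$ outside a null set and reverses the orientation. It exchanges $\wt\eta(x_u,x_v)$ and $\wt\eta(x_v,x_w)$, so it preserves $\eta_G$. In each case the integral vanishes. \qed

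\subsection{Proof of Proposition~\ref{wall}}
Put $\phi(x,y)=\wt\eta(x,y)-\wt\eta(x,\bar y)$. By (\ref{odd}),
$$\phi(x,y)=\wt\eta(x,y)+\wt\eta(\bar x,y),\qquad\phi(\bar x,y)=\phi(x,y)=-\phi(x,\bar y).$$

\begin{lemma}\label{mirror}
The fibre integral $\int_{y\in\RR^3_+}\phi(x,y)\,\phi(y,z)$ vanishes as a form in $t$ and the distinct points $x,z\in\mathring\RR^3_+$. The same holds, as a form in $t$ and $x$, when $z=x$.
\end{lemma}
\begin{proof}
The reflection $y\mapsto\bar y$ changes both the sign of the integrand and the orientation. So the integral is half of the integral over $\RR^3$. The latter is a signed sum of four terms $\int_{y\in\RR^3}\wt\eta(a,y)\,\wt\eta(y,b)$, with $a\in\{x,\bar x\}$ and $b\in\{z,\bar z\}$. If $a=b$, the integrand is a pull-back of $-\wt\eta^2=0$. If $a\ne b$, the integrand extends smoothly to the blow-up of $\RR^3\cup\{\infty\}$ at $a,b,\infty$, so the integral converges absolutely. It vanishes because $y\mapsto a+b-y$ preserves the integrand and reverses the orientation.
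\end{proof}

We show that the integral of $\Tr_V(\wt L_V^{3n})$ along $Y_A$ is zero. This statement is local on $\Sigma$, so we may use a flat root decomposition as in Section~2.3. At the vertices in $A$, give each root vector the height of its root, and give $\mathfrak t$ height zero. Then $\Tr_V$ kills every monomial of non-zero total height.

On the face, the forms $\wt\xi_v$ and $\wt\omega_{vw}$, for $v\in A$ and $w\notin A$, place only vectors of $\fb$ at $v$. Together with condition (2), this shows that every term of $\wt L_V$ has height at least zero. We may therefore discard all terms of positive height, including those with values in $N$. By (2) and (\ref{odd}), what remains is
$$\sum_{u\ne v\text{ in }A}\phi(x_u,x_v)\sum_{\alpha>0}(e_\alpha)_u\wedge(e_{-\alpha})_v+\sum_{u<v\text{ in }A}\wt\eta(x_u,x_v)\,(\one_0)_{uv}+L'.$$
The first sum is over ordered pairs. The form $L'$ is pulled back from $[0,1]\times\Conf_{V\setminus A}(\mathring M)\times\Sigma$, and it places only vectors of $\mathfrak t$ at the vertices in $A$.

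Consider a monomial in the $3n$-th power which is not killed by $\Tr_V$. It has exactly three vectors at each vertex. If none of the vectors at $A$ comes from $L'$, then the monomial contains a form of degree $3|A|$ pulled back from $[0,1]\times Y_A$. This space has dimension $3|A|-2$, so the monomial is zero.

Otherwise $L'$ places a vector of $\mathfrak t$ at some $v\in A$. The other two vectors at $v$ must then be $e_\alpha$ and $e_{-\alpha}$ for some $\alpha>0$. Hence the monomial depends on $x_v$ only through a factor $\phi(x_u,x_v)\,\phi(x_v,x_w)$, where $u,w\in A\setminus v$ and possibly $u=w$. The fibre of $Y_A\to Y_{A\setminus v}$ is $\mathring\RR^3_+$ with finitely many points removed. The integral along this fibre vanishes by Lemma~\ref{mirror}. \qed

\subsection{Homotopy of the framing}
Let $f_t$ be a smooth homotopy of framings, and let $\omega$ be a propagator for $f_0$. The automorphisms $f_0^{-1}f_t$ of $TM$ induce a $T$-equivariant isotopy of $B$ over $\Delta$. Extend its velocity to a time-dependent vector field on $C_2(M)$ tangent to all faces, and average over $T$. The flow is a map $\varphi:[0,1]\times C_2(M)\to C_2(M)$.

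Put $\wt\omega=\varphi^*\omega$, where the coefficients are identified by parallel transport along the flow lines. This closed form satisfies the conditions of Definition~\ref{adm} if the faces at time $t$ are trivialized by $f_t$. Its class does not depend on $t$, so it ends at a propagator for $f_1$. With these trivializations, the proofs of Propositions~\ref{inner} and~\ref{wall} apply to $\wt\omega$ without change. This finishes the proof of Theorem~\ref{inv}. \qed

\section{Proof of Theorem~\ref{arith}}
We build a propagator out of smooth step functions and flat sections defined over $K$. When the steps are steep and in general position, the integrals become finite sums.

\subsection{Step forms}
A \emph{profile} is a sequence $\chi=(\chi_1,\chi_2,\ldots)$ of smooth functions $\RR\to\RR$, each equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. We consider families of smooth forms indexed by all profiles. A \emph{monomial} on a manifold with corners is a family
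\begin{equation}\label{mono}
\prod_{i\in I}\chi_i(f_i)\prod_{j\in J}d\bigl(\chi_j(f_j)\bigr),
\end{equation}
where $I,J$ are \emph{disjoint} finite sets of indices, and the $f_i,f_j$ are smooth functions not depending on $\chi$. An \emph{elementary form} on $U$ is the integral along $[0,1]^l$ of a monomial on $U\times[0,1]^l$, for some $l\ge0$. Let $\cA^*$ be the sheaf of families which are locally rational linear combinations of elementary forms. We call its sections \emph{step forms}.

Step forms are stable under pull-back by smooth maps. They are stable under $d$, by Stokes' formula along $[0,1]^l$. The product of two elementary forms written with disjoint sets of indices is elementary up to sign. Near a compact set, a step form can be written with finitely many indices, so new indices are always available.

There are partitions of unity in $\cA^0$ using any prescribed infinite set of indices. Indeed, given a finite open cover $\{U_a\}$ of a compact manifold with corners, choose functions $f_a$ supported in $U_a$ such that the sets $\{f_a\ge1\}$ cover. For distinct indices $j_a$, the functions
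\begin{equation}\label{pou}
\chi_{j_a}(f_a)\prod_{b<a}\bigl(1-\chi_{j_b}(f_b)\bigr)
\end{equation}
are supported in $U_a$, have sum one, and are integer combinations of monomials.

A step form with values in a local system $F$ over $K$ is a section $\alpha$ of $\cA^*\otimes_\QQ F$. A profile $\chi$ and an embedding $\sigma:K\to\CC$ turn it into a smooth form $\alpha_{\chi,\sigma}$ with values in $F^\sigma$.

\begin{lemma}\label{step}
There are step forms $\omega$ on $C_2(M)$ and $\xi$ on $M$, with values in $q^*(E\boxtimes E)$ and $E\otimes E$, such that for all $\chi$ and $\sigma$ the form $\omega_{\chi,\sigma}$ is a propagator for $(E^\sigma,\fb^\sigma)$ with associated form $\xi_{\chi,\sigma}$.
\end{lemma}
\begin{proof}
Define complexes of step forms with values in $\cF$, $\cE\boxtimes\cE$ and the other sheaves by the same conditions on faces as before. Let $R$ be the $\QQ$-vector space of step forms of degree zero on a point.

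The radial homotopy operator is a pull-back followed by an integral along $[0,1]$, so it sends elementary forms to elementary forms up to sign. Hence the Poincar\'e lemma holds, and the closed step forms of degree zero are the locally constant functions with values in $R$. The sheaves are soft, because a section near a compact set can be multiplied by a cut-off function $\chi_j(f)$ with a new index $j$. So the step forms with values in any of our sheaves $\mathcal S$ are a soft resolution of $R\otimes_\QQ\mathcal S$. Since the spaces are compact, property (A) holds with $R\otimes_\QQ H^*(\,\cdot\,;\mathcal S)$ in place of $H^*(\,\cdot\,;\mathcal S)$. Property (B) holds too, since its proof uses only pull-backs and a partition of unity, for which we take (\ref{pou}) with new indices.

It follows that (\ref{mv}) and Lemmas~\ref{inj} and~\ref{exc} hold for step forms, with all cohomology groups tensored with $R$. We now make the initial choices of Section~\ref{exist} within step forms. Take an oriented chart $(y_1,y_2)$ of $S^2$ with image $\RR^2$, extend $d\chi_1(y_1)\,d\chi_2(y_2)$ by zero, and let $\eta$ be its projection to the forms which are odd under $s$ and the antipodal map. Its integral is one for every $\chi$. A primitive $\eta'$ on the lower hemisphere exists by (A). Obtain $\wt\br$ by patching local flat lifts with (\ref{pou}), using indices which do not occur in $\eta'$. Then $\omega_B$ is a step form.

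The rest of Section~\ref{exist} uses only (\ref{mv}), the two lemmas, pull-backs and rational linear combinations. It produces a closed step form $\omega$ which satisfies (1)--(3) of Definition~\ref{adm} and whose image on $\gamma\times\gamma'$ is exact. These properties pass to every $\omega_{\chi,\sigma}$.
\end{proof}

\begin{lemma}\label{count}
Let $X$ be a compact oriented manifold with corners, and let $\Lambda\subset K$ be an additive subgroup. Let $\alpha$ be a $K$-valued step form of top degree on $X$ which is locally a combination of elementary forms with coefficients in $\Lambda$. Then there are a profile $\chi$ and an element $z\in\Lambda$ such that $\int_X\alpha_{\chi,\sigma}=\sigma(z)$ for all $\sigma$.
\end{lemma}
\begin{proof}
Use a partition of unity (\ref{pou}) with new indices, subordinate to small coordinate cubes. It gives a finite expression, valid for all $\chi$ and $\sigma$,
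$$\int_X\alpha_{\chi,\sigma}=\sum_a\sigma(c_a)\int_{[0,1]^{l_a}}m_a,$$
where $c_a\in\Lambda$ and each $m_a$ is a monomial of top degree. It suffices to find a profile for which all these integrals are integers.

Let $1,\ldots,r$ include all the indices which occur. Consider one of the monomials, written as in (\ref{mono}) on $[0,1]^l$, and put $g=(f_j)_{j\in J}:[0,1]^l\to\RR^J$. Here $|J|=l$. By Sard's theorem, for almost every $t\in(0,1)^r$ the point $t_J=(t_j)_{j\in J}$ is a regular value of $g$ outside the image of the boundary. Then $g^{-1}(t_J)$ is finite. Since $I$ and $J$ are disjoint, almost every $t$ also satisfies $f_i(x)\ne t_i$ for all $i\in I$ and $x\in g^{-1}(t_J)$. Fix $t$ with these properties for all the $m_a$.

Choose each $\chi_j$, $j\le r$, with derivative supported in a sufficiently small interval about $t_j$. The monomial is then supported in disjoint neighbourhoods of the points of $g^{-1}(t_J)$. Each neighbourhood is mapped diffeomorphically by $g$ onto an open set containing the support of $\prod_{j\in J}d\chi_j$, and on it each $\chi_i(f_i)$ is constantly $0$ or constantly $1$. So each point contributes $0$ or $\pm1$.
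\end{proof}

\subsection{Proof of the theorem}
A power of a step form need not be a step form, because indices are repeated. We avoid this by polarization. For smooth propagators $\omega^1,\ldots,\omega^{3n}$ we claim that
\begin{equation}\label{pol}
(2n)!\,(3n)!\,I_n=\int_{C_{2n}(M)}\Tr_V\bigl(L_V(\omega^1)\cdots L_V(\omega^{3n})\bigr).
\end{equation}
Indeed, a convex combination of propagators is a propagator, and $L_V$ is linear. So Theorem~\ref{inv} gives, for all $t_1,\ldots,t_{3n}>0$,
$$(2n)!\,(3n)!\,\Bigl(\sum_it_i\Bigr)^{3n}I_n=\int_{C_{2n}(M)}\Tr_V\Bigl(\Bigl(\sum_it_iL_V(\omega^i)\Bigr)^{3n}\Bigr).$$
The coefficient of $t_1\cdots t_{3n}$ yields (\ref{pol}).

Now take $(\omega,\xi)$ from Lemma~\ref{step}. By renumbering the indices, make $3n$ copies $(\omega^i,\xi^i)$ of it which use pairwise disjoint sets of indices. Then
$$\alpha=\Tr_V\bigl(L_V(\omega^1)\cdots L_V(\omega^{3n})\bigr)$$
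is a $K$-valued step form on $C_{2n}(M)$. By (\ref{pol}), the integral of $\alpha_{\chi,\sigma}$ is $(2n)!\,(3n)!\,I_n(M,E^\sigma)$ for all $\chi$ and $\sigma$. Lemma~\ref{count} with $\Lambda=K$ proves the first assertion of Theorem~\ref{arith}.

Suppose that $K$ is a number field with ring of integers $\mathcal O_K$. Cover $M$ by the relative interiors of finitely many compact sets, near each of which a flat basis of $E$ is fixed. Cover $C_2(M)$ and $M$ in the same way by compact sets near which $\omega$ and $\xi$ are finite sums $\sum_a\alpha_a\otimes e_a$, with $\alpha_a$ elementary and $e_a$ flat. A locally constant function on a compact set takes finitely many values. So the coordinates of the $e_a$ in the chosen bases, together with the values of $\Tr$ on basis vectors, form a finite subset of $K$ which does not depend on $n$. Let $D_0$ be a common denominator of this set.

Each term of $\alpha$ has $3n$ factors from the forms $L_V(\omega^i)$ and $2n$ factors $\Tr$. Hence Lemma~\ref{count} applies with $\Lambda=(2D_0)^{-5n}\mathcal O_K$, and we may take $D=(2D_0)^5$. \qed

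\section{Proof of Corollary~\ref{cor}}
The $S_{n+1}$ are polynomials in $I_1,\ldots,I_n$ with rational coefficients, so it is enough to treat the $I_n$.

\subsection{Closed manifolds}
The fibre $\mathfrak g$ of $E$ has a form over $\QQ$. Thus $\mathrm{Hom}(\pi_1(M),\mathrm{Aut}\,\mathfrak g)$ is an affine variety defined over $\QQ$, and its $\overline\QQ$-points are dense. By Weil's theorem \cite{W2}, the condition $H^1(M;E)=0$ implies that the conjugacy class of the holonomy is open in this variety. So the class contains a $\overline\QQ$-point. Since $\pi_1(M)$ is finitely generated, $E$ is defined over a number field. Theorem~\ref{arith} gives (1).

\subsection{Hyperbolic manifolds}
We use the following two known facts. Let $\Gamma\subset SL_2(\CC)$ be the preimage of the holonomy group, and let $\Gamma^{(2)}$ be the subgroup generated by the squares.
\begin{itemize}
\item[(a)] The invariant trace field $k=\QQ(\operatorname{tr}\Gamma^{(2)})$ is a number field. The $k$-span $Q$ of $\Gamma^{(2)}$ is a quaternion algebra over $k$, with $Q\otimes_k\CC=M_2(\CC)$ \cite[Chapter~3]{MR}.
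\item[(b)] The restriction map $H^1(M;E)\to H^1(\gamma;E)$ is injective. For closed $M$ this is the Calabi--Weil theorem $H^1(M;E)=0$ \cite{W1}. For cusped $M$ it is the infinitesimal form of the theorem that the traces of the components of $\gamma$ are local coordinates on the character variety \cite{Po,MP}.
\end{itemize}

The group $\Gamma$ normalizes $Q$. So the elements of trace zero in $Q$ define a form of $E$ over $k$. On a boundary torus we can choose a standard basis $e,h,f$ of $\mathfrak{sl}_2(\CC)$ in which the holonomy consists of maps $\exp(c\operatorname{ad}e)$. The holonomy $U$ along the component of $\gamma$ has $c\ne0$. Then $\fb=\CC e\oplus\CC h$ is the image of $U-1$, so it is also defined over $k$. Both $\fh$ and $E/\fb$ have trivial holonomy.

It remains to check regularity, which we do over $\CC$. We have $H^0(M;E)=0$ since $\Gamma$ is irreducible. Thus there is an exact sequence
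$$0\to H^0(\Sigma;E/\fb)\to H^1(M;\cE)\to H^1(M;E)\to H^1(\Sigma;E/\fb).$$
On each component of $\gamma$, the first cohomology of $E$ is the cokernel of $U-1$. So $H^1(\gamma;E)\cong H^1(\gamma;E/\fb)$, and the last map in the sequence is injective by (b). Hence $H^1(M;\cE)\cong H^0(\Sigma;E/\fb)$.

Under this identification, the map to $H^1(\gamma;\fh)$ is the connecting map of $0\to\fh\to E/\fn\to E/\fb\to0$. On each torus it sends $f$ to $(U-1)f\equiv c\,h$ modulo $\fn$, up to sign. It is therefore an isomorphism, and $(E,\fb)$ is regular. Theorem~\ref{arith} with $K=k$ gives (2). \qed

\end{document}
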